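\documentclass[10pt]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ex}{\mathcal{E}}
\newcommand{\Df}{\mathcal{D}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\dd}{\textnormal{d}}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\loc}{loc}

\def\le{\leqslant}
\def\ge{\geqslant}

\begin{document}

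\title[The optimal exponent in Caffarelli's theorem]{The Optimal Exponent in Caffarelli's $C^{1,\alpha}$ Theorem for Small Contrast}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The best H\"older exponent for gradients of strictly convex solutions to $\lambda\le\det D^2u\le\Lambda$ is determined exactly in every dimension $n\ge3$, provided $\Lambda/\lambda\le K_0(n)$. The estimate holds at the endpoint, and the extremal singularity is a self-similar function with axial symmetry.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Overview}

Let $u$ be a strictly convex function in a convex domain $\Omega\subset\R^n$. We study the Monge--Amp\`ere equation with a measurable right hand side that lies between two positive constants,
\begin{equation}\label{MA}
\lambda\le\det D^2u\le\Lambda .
\end{equation}
It is understood in the sense of Alexandrov. The ratio $K=\Lambda/\lambda$ will be called the \emph{contrast}. By a theorem of Caffarelli \cite{C3}, the gradient of $u$ is locally H\"older continuous, with an exponent that depends only on $n$ and $K$. This paper is concerned with the value of that exponent.

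\begin{definition}
The \emph{optimal exponent} $\alpha_n(K)$ is the supremum of all $\alpha\in(0,1)$ such that every strictly convex solution of \eqref{MA} in dimension $n$, with $\Lambda/\lambda=K$, belongs to $C^{1,\alpha}_{\loc}$.
\end{definition}

Caffarelli's $W^{2,p}$ estimates \cite{C2} imply that $\alpha_n(K)\to1$ as $K\to1$. Wang's self-similar examples \cite{Wa} show that $\alpha_n(K)\to0$ as $K\to\infty$. Lower bounds in terms of the geometry of sections were given by Forzani and Maldonado \cite{FM}. In the plane, the partial Legendre transform leads to a $\sqrt K$-quasiconformal mapping and hence to the exponent $K^{-1/2}$; see Nikolaev and Shefel' \cite{NS} for the quasiconformal approach. The companion problem of Hessian integrability \cite{DFS} has recently been solved in the plane by Lu, Yan, Yu and Zhou \cite{LYYZ}; see \cite{W2p} for higher dimensions. For linear equations of divergence form in the plane, the best H\"older exponent was found by Piccinini and Spagnolo \cite{PS}.

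When $n\ge3$ the partial Legendre transform no longer makes the equation linear. To our knowledge $\alpha_n(K)$ has not been found for any $n\ge3$ and any $K>1$, nor has its derivative at $K=1$. We find $\alpha_n(K)$ for all $n\ge3$ and all $K$ in an interval $(1,K_0]$. The number $K_0=K_0(n)>1$ is not explicit, and larger contrasts are not covered.

Let us first describe the worst singularity. Write $x=(x_1,x')\in\R\times\R^{n-1}$, and let $\nabla'$ denote the gradient in $x'$. To an exponent $\alpha$ we attach the numbers $a$ and $b$ given by
\begin{equation}\label{ab}
a=\frac1{1+\alpha}\,,\qquad a+(n-1)b=\frac n2 .
\end{equation}

\begin{theorem}\label{ThU}$\textnormal{\textsc{(Extremal Solution)}}$
Let $n\ge3$ and $1<K\le K_0(n)$. There are $\alpha\in(0,1)$ and a strictly convex function $U\in C^1(\R^n)$, depending only on $|x_1|$ and $|x'|$, such that
\begin{equation}\label{selfsim}
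U(t^ax_1,t^bx')=t\,U(x)\,,\qquad t>0,
\end{equation}
and
\begin{equation}\label{switch}
\det D^2U=\begin{cases}\lambda&\textnormal{where }\ (n-1)\,x_1\partial_1U>\langle x',\nabla'U\rangle,\\
\Lambda&\textnormal{where }\ (n-1)\,x_1\partial_1U<\langle x',\nabla'U\rangle.\end{cases}
\end{equation}
The function $U$ is a solution of \eqref{MA} in $\R^n$. As $K\to1$,
\begin{equation}\label{expansion}
\alpha=1-\frac{\kappa_n}2\log K+O\big((K-1)^2\big)\,,\qquad
\kappa_n=\frac{4\,\Gamma(\frac n2)}{\sqrt{\pi n}\;\Gamma(\frac{n-1}2)}\Big(1-\frac1n\Big)^{\frac{n-1}2}.
\end{equation}
\end{theorem}

On the axis we have $U(x_1,0)=c\,|x_1|^{1+\alpha}$ with $c>0$. Thus $\alpha_n(K)\le\alpha$. Our main result is the opposite inequality.

\begin{theorem}\label{ThMain}$\textnormal{\textsc{(Optimal Exponent)}}$
Let $n\ge3$ and $1<K\le K_0(n)$, and let $\alpha$ be as in Theorem \ref{ThU}. For every strictly convex solution $u$ of \eqref{MA} and every compact set $F\subset\Omega$ there is a constant $C$ such that
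\begin{equation}\label{biHolder}
C^{-1}|x-y|^{1/\alpha}\le|\nabla u(x)-\nabla u(y)|\le C\,|x-y|^{\alpha}\,,\qquad x,y\in F .
\end{equation}
Neither exponent can be improved. In particular, $\alpha_n(K)=\alpha$.
\end{theorem}

No symmetry or self-similarity of $u$ is assumed. The answer depends on the dimension, since $\kappa_3=4/(3\sqrt3)=0.769\ldots$ while $\kappa_n\to4/\sqrt{2\pi e}=0.967\ldots$ as $n\to\infty$. The exact value is obtained from a single equation of first order,
\begin{equation}\label{ODE}
s(1-s)\,\frac{w'}{w}=1-ns+\frac{(ns-2a)\,\big(1-as-b(1-s)\big)\,w}{ab+\big(bs+a(1-s)-ab\big)\,w}\,.
\end{equation}

\begin{theorem}\label{ThODE}$\textnormal{\textsc{(Equation for the Exponent)}}$
Let $n\ge3$, $1<K\le K_0(n)$, $\alpha=\alpha_n(K)$ and $s_0=2a/n$. Equation \eqref{ODE} has exactly one positive solution $w_-$ on $(0,s_0]$ with $w_-(0+)=b/(1-b)$, and exactly one positive solution $w_+$ on $[s_0,1)$ with $w_+(1-)=a/(1-a)$. They satisfy
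\begin{equation}\label{Kformula}
K=\frac{w_+(s_0)}{w_-(s_0)}\,.
\end{equation}
\end{theorem}

The right hand side of \eqref{Kformula} depends only on $n$ and $\alpha$. It is the function inverse to $\alpha_n$, see Remark \ref{RemInv}. We also show that the exponent is attained in only one way.

\begin{theorem}\label{ThRigid}$\textnormal{\textsc{(Rigidity)}}$
In the setting of Theorem \ref{ThMain}, suppose that $0\in\Omega$, $u(0)=0$, $\nabla u(0)=0$ and
\[\limsup_{x\to0}\frac{u(x)}{|x|^{1+\alpha}}>0 .\]
Then there are numbers $t_k\to0$ and matrices $A_k$, with $|\det A_k|=t_k^{n/2}$, such that $t_k^{-1}u(A_kx)\to U(x)$ uniformly in the unit ball.
\end{theorem}

Here is an outline of the proof of Theorem \ref{ThMain}. We follow the width of the sections of $u$ in a fixed direction, and compare it with the width of the sections of $U$ in the direction of the axis. From one scale to the next, the logarithm of the ratio of the widths changes by a sum of three terms. The first is nonnegative, the second telescopes, and the third is quadratic in $u-U$. A splitting of logarithmic increments into telescoping and quadratic terms is also used in \cite{IKO}, for the distance between two integral curves.

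The sign of the first term comes from an explicit solution $m$ of the equation linearized at $U$. It changes sign exactly where $\det D^2U$ jumps, like the adjoint state in Pontryagin's maximum principle. Since $m$ vanishes only to first order, the first term controls the square of a weak norm of $\det D^2u-\det D^2U$. Estimates of this kind are familiar in bang-bang control, see \cite{CWW}. The quadratic terms are summed by an iteration in the manner of Campanato and Caffarelli \cite{C2}, run around $U$ instead of a paraboloid. Compared with the first terms they carry an extra factor $\log K$, so they can be absorbed when the contrast is small.

This last step leaves open the following

\begin{question}
Let $n\ge3$. Is $\alpha_n(K)$, for every $K>1$, the exponent of an axially symmetric solution of \eqref{selfsim} and \eqref{switch}?
\end{question}

\section{Background}

From now on $n\ge3$. Multiplying $u$ by a constant, we may assume that
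\[\lambda=e^{-\eps},\qquad\Lambda=e^{\eps},\qquad\eps=\tfrac12\log K\in(0,\eps_0].\]
The number $\eps_0=\eps_0(n)\le1$ will be decreased finitely many times, and $K_0=e^{2\eps_0}$. Unless stated otherwise, $c$, $C$ and the constants in $O(\cdot)$ depend only on $n$. \emph{They never depend on $\eps$.} We write $B_R$ for the ball of radius $R$ about the origin, $\Sph$ for the unit sphere, and $|A|$ for the operator norm of a matrix.

\subsection{Alexandrov solutions}\label{SecAlex}
A convex function satisfies \eqref{MA} if
\[\lambda|F|\le|\partial u(F)|\le\Lambda|F|\qquad\textnormal{for all Borel sets }F\subset\Omega .\]
We denote by $\det D^2u$ the density of the measure $F\mapsto|\partial u(F)|$. For $u\in W^{2,n}_{\loc}$ it agrees with the pointwise determinant. These measures converge weakly under locally uniform convergence of convex functions. Condition \eqref{MA} is preserved when we add an affine function to $u$, and under the \emph{renormalizations}
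\begin{equation}\label{renorm}
u\ \longmapsto\ |\det A|^{-2/n}\,u(x_0+Ax).
\end{equation}
A strictly convex solution is of class $C^1$, and its gradient is a homeomorphism onto an open set. In that set the Legendre transform $u^*$ satisfies $\nabla u^*=(\nabla u)^{-1}$. Hence $u^*$ is locally a strictly convex solution with the same contrast.

A solution is \emph{normalized} if it vanishes on the boundary of a convex domain $S$ with $B_1\subset S\subset B_n$. We shall use the following facts about normalized solutions. They can be found, together with the above, in the book \cite{Fi}.
\begin{enumerate}
\item[(A)] (Alexandrov's estimate.) The minimum point $x_0$ satisfies $\dist(x_0,\partial S)\ge c$.
\item[(B)] (Pogorelov, Calabi.) There is a unique convex $v$ with $\det D^2v=1$ in $S$ and $v=0$ on $\partial S$. It is smooth, $|v|\le C$, and its derivatives on $S'\Subset S$ are bounded in terms of their order, $n$ and $\dist(S',\partial S)$.
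\item[(C)] (Caffarelli \cite{C2}.) If $p<\infty$ and $\eps\le\eps(n,p)$, then the norm of $u$ in $W^{2,p}(S')$ is bounded in terms of $n$, $p$ and $\dist(S',\partial S)$.
\end{enumerate}

\subsection{Mixed discriminants}
Let $[A_1,\dots,A_n]$ be the symmetric multilinear form on symmetric matrices for which $[A,\dots,A]=\det A$. On positive semidefinite matrices it is nonnegative, and therefore monotone in each argument. We have
\begin{equation}\label{cofform}
n\,[\xi\otimes\xi,A,\dots,A]=\langle(\cof A)\,\xi,\xi\rangle\,,\qquad\xi\in\R^n .
\end{equation}
In particular, $0\le A\le B$ implies $\cof A\le\cof B$. The cofactor matrix of a Hessian is divergence free. Polarizing this identity and integrating by parts, one finds
\begin{equation}\label{parts}
\int\psi\,[D^2h,D^2h,D^2v,\dots,D^2v]=-\int[D^2\psi,\nabla h\otimes\nabla h,D^2v,\dots,D^2v]
\end{equation}
when $\psi$ has compact support. Indeed, both sides equal $\int h\,[D^2\psi,D^2h,D^2v,\dots,D^2v]$. By approximation, \eqref{parts} holds for $\psi,h,v\in W^{2,p}$ with $p>n$.

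\subsection{Self-similar functions}
Let $a$ be close to $\frac12$, and let $b$ be given by \eqref{ab}. Put
\[\delta_tx=(t^ax_1,t^bx')\,,\qquad Z(x)=(ax_1,bx').\]
Then $\det\delta_t=t^{n/2}$. A function $\varphi$ on $\R^n\setminus\{0\}$ has \emph{degree} $k$ if $\varphi\circ\delta_t=t^k\varphi$ for all $t>0$. It is then determined by its values on $\Sph$, and
\begin{equation}\label{Euler}
\langle\nabla\varphi,Z\rangle=k\varphi\,,\qquad\dv(\varphi Z)=\Big(k+\frac n2\Big)\varphi
\end{equation}
wherever $\varphi$ is differentiable. A function is \emph{symmetric} if it is invariant under the group $O(1)\times O(n-1)$. On $\Sph$ a symmetric function depends only on the angle $\vartheta=\arccos|x_1|\in[0,\pi/2]$. Up to a constant factor, the only symmetric harmonic quadratic form is
\[P(x)=(n-1)x_1^2-|x'|^2,\qquad P|_{\Sph}=n\cos^2\vartheta-1 .\]
We record two averages,
\begin{equation}\label{averages}
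\frac1{|\Sph|}\int_{\Sph}P^2=\frac{2(n-1)}{n+2}\,,\qquad\frac1{|\Sph|}\int_{\Sph}|P|=\kappa_n .
\end{equation}
For the second one, note that $(1-nt^2)(1-t^2)^{(n-3)/2}$ is the derivative of $t(1-t^2)^{(n-1)/2}$.

\section{The extremal solution, proof of Theorem \ref{ThU}}\label{SecU}

Let $\mathcal Y$ be the space of symmetric functions in $L^\infty(\Sph)$. Let $\mathcal X$ be the space of symmetric functions in $C^{1,1}(\Sph)$ that are orthogonal to $P$. Given $a$ near $\frac12$ and $\varphi\in\mathcal X$, denote by $U_{a,\varphi}$ the function of degree $1$ that equals $\frac12+\varphi$ on $\Sph$. Its Hessian determinant has degree $0$, so it defines an element
\[\Psi(a,\varphi)=\det D^2U_{a,\varphi}\in\mathcal Y .\]
This is a polynomial in $\varphi$ and its first two derivatives, with coefficients that are smooth in $a$ and $x$. Hence $\Psi$ is a smooth map between Banach spaces. Since $U_{1/2,0}=\frac12|x|^2$, we have $\Psi(\frac12,0)=1$.

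The function $t=2U_{a,0}$ is defined by $t^{-2a}x_1^2+t^{-2b}|x'|^2=1$. Differentiation at $a=\frac12$ gives $\partial_aU_{a,0}=-\frac2{n-1}P\log|x|$. As $\Delta(P\log|x|)=(n+2)P/|x|^2$, the differential of $\Psi$ at $(\frac12,0)$ is
\begin{equation}\label{differential}
(\dot a,\dot\varphi)\ \longmapsto\ (\Delta_{\Sph}+2n)\dot\varphi-\frac{2(n+2)}{n-1}\,\dot a\,P .
\end{equation}
This is an isomorphism of $\R\times\mathcal X$ onto $\mathcal Y$. To see it, let $f\in\mathcal Y$ be orthogonal to $P$. By symmetry, $f$ is orthogonal to all spherical harmonics of degree two. So $(\Delta_{\Sph}+2n)\varphi=f$ has a unique symmetric solution orthogonal to $P$, and this solution lies in $W^{2,p}(\Sph)$ for every $p<\infty$. Then $\Delta_{\Sph}\varphi$ is bounded, that is,
\[(\varphi'\sin^{n-2}\vartheta)'=O(\sin^{n-2}\vartheta).\]
Integration shows that $\varphi'/\sin\vartheta$ is bounded, and then so is $\varphi''$. Thus $\varphi\in\mathcal X$.

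By the inverse function theorem, $\Psi$ is injective on a closed ball $\mathcal B$ centered at $(\frac12,0)$, and every $f\in\mathcal Y$ close to $1$ has a preimage in $\mathcal B$ at distance at most $C\|f-1\|_\infty$ from the center. We apply this to the functions
\[f_\beta=\begin{cases}e^{-\eps},&\vartheta<\beta,\\ e^{\eps},&\vartheta>\beta,\end{cases}\qquad0\le\beta\le\frac\pi2 .\]
The resulting function $U=U_\beta$ and its exponent $a$ satisfy
\begin{equation}\label{Uclose}
|a-\tfrac12|+\big\|U-\tfrac12|x|^2\big\|_{C^{1,1}(B_2\setminus B_{1/4})}\le C\eps .
\end{equation}
By self-similarity, $D^2U$ is locally bounded and locally uniformly positive in $\R^n\setminus\{0\}$. The first derivatives of $U$ have the positive degrees $1-a$ and $1-b$. Hence $U$ extends to a strictly convex $C^1$ function on $\R^n$, with $U(0)=0$ and $\nabla U(0)=0$. Its gradient is locally bi-Lipschitz away from the origin, so $U$ is an Alexandrov solution of \eqref{MA}. Moreover, $U\to\frac12|x|^2$ locally uniformly as $\eps\to0$. By convexity the gradients converge locally uniformly as well.

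It remains to choose $\beta$. Consider the function of degree $1$,
\begin{equation}\label{zdef}
z=z_\beta=(n-1)\,x_1\partial_1U-\langle x',\nabla'U\rangle .
\end{equation}
By \eqref{Uclose}, the norm of $z-P$ in $C^{0,1}(\Sph)$ is at most $C\eps$. We claim that $z_\beta\in C(\Sph)$ depends continuously on $\beta$. If $\beta_j\to\beta$, then every subsequence of the corresponding pairs $(a_j,\varphi_j)$ has a further subsequence that converges in $\R\times C^1(\Sph)$ to a point of $\mathcal B$. By weak continuity of the Monge--Amp\`ere measure, $\Psi$ takes that point to $f_\beta$. The claim follows, because $\Psi$ is injective on $\mathcal B$.

The value of $z_\beta$ at the angle $\vartheta=\beta$ is positive for $\beta=0$ and negative for $\beta=\pi/2$. We fix any $\beta$ for which this value is zero, and write
\[f_0=\det D^2U .\]
On $[0,\pi/2]$ the function $P$ has a single zero $\vartheta_*$, and $P'(\vartheta_*)<0$. Therefore $\beta=\vartheta_*+O(\eps)$, and
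\begin{equation}\label{zsign}
\sgn z=\sgn(\beta-\vartheta)\,,\qquad|z|\ge c\,|\vartheta-\beta|\qquad\textnormal{on }\Sph .
\end{equation}
This proves \eqref{switch}.

Finally, $f_0-1=-\eps\sgn P+O(\eps^2)$ in $L^1(\Sph)$. We expand $\Psi$ to first order and integrate against $P$. By \eqref{differential} and \eqref{averages},
\[4\,(a-\tfrac12)=\kappa_n\eps+O(\eps^2).\]
Since $\alpha=1/a-1$, we obtain \eqref{expansion}. In particular, $b<\frac12<a$ and $\alpha<1$. The proof of Theorem \ref{ThU} is complete. \qed

\section{The adjoint solution}

The density $f_0$ jumps across the hypersurface $\Sigma=\{z=0\}$. This is also the zero set of the function
\[\rho(x)=|x_1|-\cos\beta\,\Big(\frac{|x'|}{\sin\beta}\Big)^{a/b}.\]
It has degree $a$ and the same sign as $z$. As $1<a/b<2$, it is Lipschitz in $B_9$ with a constant independent of $\eps$. Let
\[\bA=\cof D^2U=f_0\,(D^2U)^{-1},\qquad L\varphi=\sum_{i,j}\bA_{ij}\,\partial_{ij}\varphi=\dv(\bA\nabla\varphi).\]

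\begin{lemma}\label{LemAdj}$\textnormal{\textsc{(Adjoint Solution)}}$
There is a symmetric function $m\in C^{1,1}_{\loc}(\R^n\setminus\{0\})$ of degree $-n/2$ which has the same sign as $\rho$ and satisfies $Lm=0$ almost everywhere. On every compact set $F\subset\R^n\setminus\{0\}$,
\begin{equation}\label{mbounds}
|m|+|\nabla m|+|D^2m|\le C_F\,,\qquad|\rho|\le C_F\,|m|,
\end{equation}
with $C_F$ independent of $\eps$. Moreover, $m\to P\,|x|^{-n-2}$ in $C^1_{\loc}(\R^n\setminus\{0\})$ as $\eps\to0$.
\end{lemma}

\begin{proof}
First we observe that $U$ is smooth on either side of $\Sigma$, up to $\Sigma\setminus\{0\}$, with bounds on compact sets that do not depend on $\eps$. Away from $\Sigma$ this follows from \eqref{Uclose} and (B), because $f_0$ is locally constant there. Near the angle $\beta$, the relation $\Psi(a,\varphi)=e^{\pm\eps}$ is an ordinary differential equation for $\varphi$ with smooth coefficients. It is linear in $\varphi''$, and the coefficient of $\varphi''$ is $1+O(\eps)$. Differentiating this equation, we bound the higher derivatives on each side.

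Let $E=\diag(n-1,-1,\dots,-1)$, so that $z=\langle\nabla U,Ex\rangle$. As $E$ is traceless, $\det D^2(U\circ e^{tE})=f_0\circ e^{tE}$. Differentiation at $t=0$ yields
\begin{equation}\label{Lz}
Lz=0\qquad\textnormal{off }\Sigma .
\end{equation}
Next, differentiation of the identity $\langle\nabla U,Z\rangle=U$ gives
\[Z^*:=D^2U\,Z=\big((1-a)\,\partial_1U,\ (1-b)\,\nabla'U\big).\]
This field is locally Lipschitz off the origin. The function $\langle Z,Z^*\rangle$ is positive there and has degree $1$. There is a positive symmetric function $\mu$ of degree $-\frac{n+2}2$, with $\mu(1,0)=1$, such that
\begin{equation}\label{mu}
\nabla\log\mu=-\frac{n+2}2\,\frac{Z^*}{\langle Z,Z^*\rangle}\,.
\end{equation}
Indeed, define $\log\mu$ on $\Sph$ by integrating the right hand side along meridians, and extend $\mu$ with the stated degree. On $\Sph$ the two sides of \eqref{mu} agree in tangential directions. They also agree in the direction $Z$, by \eqref{Euler}. Both sides scale in the same way under $\delta_t$, so they agree everywhere. In particular, $\mu$ is locally of class $C^{1,1}$ off the origin, with uniform bounds. By \eqref{Uclose}, $\mu\to|x|^{-n-2}$ as $\eps\to0$.

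It follows from \eqref{mu} that
\[z^2\bA\nabla\mu=-\frac{n+2}2\,\frac{f_0\,z^2\mu}{\langle Z,Z^*\rangle}\;Z .\]
The scalar factor has degree $-n/2$. By \eqref{Euler} this field is divergence free off $\Sigma$. Together with \eqref{Lz}, this gives
\[z\,L(z\mu)=\dv(z^2\bA\nabla\mu)+z\mu\,Lz=0\qquad\textnormal{off }\Sigma .\]

On $\Sph$, the one-sided derivatives $z'(\beta\pm)$ with respect to $\vartheta$ equal $P'(\vartheta_*)+O(\eps)$. Put
\[m=\begin{cases}z\mu,&z\ge0,\\ \sigma z\mu,&z\le0,\end{cases}\qquad\sigma=\frac{z'(\beta-)}{z'(\beta+)}=1+O(\eps).\]
The choice of $\sigma$ makes $\nabla m$ continuous across $\Sigma$. Hence $m\in C^{1,1}_{\loc}$, the first bound in \eqref{mbounds} holds, and $Lm=0$ almost everywhere. The second bound follows from \eqref{zsign} and scaling, since $|\rho|\le C|\vartheta-\beta|$ on $\Sph$. Finally, $m\to P|x|^{-n-2}$ locally uniformly, and the bound on $D^2m$ upgrades this to convergence in $C^1$.
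\end{proof}

\section{Excess and deficit}

Let $\mathcal F_\eps$ be the family of convex functions in $B_4$ that satisfy $e^{-\eps}\le\det D^2u\le e^\eps$. For $u\in\mathcal F_\eps$ we put
\[g=g_u=\frac{\det D^2u-f_0}{\eps}\,.\]
The density $f_0$ takes the least admissible value where $\rho>0$, and the greatest where $\rho<0$. Therefore
\begin{equation}\label{gsign}
|g|\le3\,,\qquad\rho\,g\ge0\,,\qquad m\,g\ge0\qquad\textnormal{almost everywhere.}
\end{equation}

\begin{definition}
Let $r=\frac{2n}{n-1}$. The \emph{excess} and the \emph{deficit} of $u\in\mathcal F_\eps$ are
\[\Ex(u)=\min_{\ell\ \textnormal{affine}}\|u-U-\ell\|_{L^r(B_4)}\,,\qquad\Df(u)=\int_{B_4}\rho\,g_u .\]
We also write
\[N(u)=\Ex(u)+\eps\,\Df(u)^{1/2}.\]
\end{definition}

Note that $0\le\Df(u)\le C$. The argument $u$ is dropped when there is no risk of confusion.

\begin{lemma}\label{LemTrace}
Let $u\in\mathcal F_\eps$, and let $\phi$ be a Lipschitz function with compact support in $B_4$. Then
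\begin{equation}\label{trace}
\int_{B_4}|g|\le C\,\Df^{1/2},\qquad\int|g\,\phi|\le C\,\Df^{1/2}\Big(\int\langle\bA\nabla\phi,\nabla\phi\rangle\Big)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Consider a chord of $B_4$ parallel to the $x_1$-axis. The part of it on which $|\rho|<t$ has length at most $4t$. Thus $\int|g|\,\dd x_1\le12t+t^{-1}\int\rho g\,\dd x_1$ for all $t>0$. Optimizing in $t$, we obtain
\begin{equation}\label{bathtub}
\Big(\int|g|\,\dd x_1\Big)^2\le48\int\rho\,g\,\dd x_1 .
\end{equation}
Next, $|\partial_1\phi|^2\le\partial_{11}U\,\langle(D^2U)^{-1}\nabla\phi,\nabla\phi\rangle$, and $\int\partial_{11}U\,\dd x_1\le C$ because $\nabla U$ is bounded in $B_4$. Hence, on almost every chord,
\[\sup|\phi|^2\le\Big(\int|\partial_1\phi|\,\dd x_1\Big)^2\le C\int\langle\bA\nabla\phi,\nabla\phi\rangle\,\dd x_1 .\]
Both inequalities in \eqref{trace} now follow from the Cauchy--Schwarz inequality in $x'$.
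\end{proof}

\begin{lemma}\label{LemSmall}
Let $p=4n^2$. For every $\omega\in(0,1)$ there is $\eta(\omega)\in(0,\omega]$ with the following property. If $\eps\le\eta(\omega)$, $u\in\mathcal F_\eps$ and $\Ex(u)\le\eta(\omega)$, then $u,U\in W^{2,p}(B_3)$ and
\begin{equation}\label{small}
\|D^2u-I\|_{L^p(B_3)}+\|D^2U-I\|_{L^p(B_3)}+\|\nabla U-x\|_{L^\infty(B_3)}\le\omega .
\end{equation}
\end{lemma}

\begin{proof}
The third term tends to zero with $\eps$. The second is a special case of the first, since $\Ex(U)=0$. So let $\eps_j\to0$, $u_j\in\mathcal F_{\eps_j}$ and $\Ex(u_j)\to0$. After subtraction of affine functions, $u_j\to\frac12|x|^2$ in $L^r(B_4)$. By convexity the convergence is locally uniform. Fact (C), applied in the sets $\{u_j<7\}$, shows that $u_j$ is bounded in $W^{2,2p}(B_{7/2})$ for large $j$.

The functions $\Delta u_j-n(\det D^2u_j)^{1/n}$ are nonnegative and tend to zero in the sense of distributions. Hence they tend to zero in $L^1(B_3)$. A positive matrix whose trace is close to $n$ and whose determinant is close to $1$ is close to $I$. Thus $D^2u_j\to I$ in measure, and therefore in $L^p(B_3)$.
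\end{proof}

\begin{lemma}\label{LemHarm}$\textnormal{\textsc{(Harmonic Approximation)}}$
Under the hypotheses of Lemma \ref{LemSmall}, let $h=u-U-\ell$, where $\ell$ realizes the excess. Then
\begin{equation}\label{energy}
\int_{B_2}\big\langle\cof(D^2u+D^2U)\nabla h,\nabla h\big\rangle\le CN^2,\qquad\int_{B_2}|\nabla h|\le CN .
\end{equation}
Moreover, $h=H+v$ in $B_2$, where $H$ is harmonic and
\begin{equation}\label{Hv}
\|H\|_{L^r(B_2)}\le CN\,,\qquad\|v\|_{L^r(B_2)}\le C\omega N+C\eps\,\Df^{1/2}.
\end{equation}
The constants do not depend on $\omega$.
\end{lemma}

\begin{proof}
The matrix
\[\bB=\int_0^1\cof\big((1-t)D^2U+tD^2u\big)\,\dd t\]
is divergence free, and $\sum\bB_{ij}\partial_{ij}h=\det D^2u-f_0$. Thus, in $B_3$,
\begin{equation}\label{heq}
\dv(\bB\nabla h)=\sum_{i,j}\partial_{ij}(\bB_{ij}h)=\eps g .
\end{equation}
Restricting the integration to $\frac13\le t\le\frac23$, we see that
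\begin{equation}\label{Blower}
3^n\,\bB\ge\cof(D^2u+D^2U)\ge\bA .
\end{equation}
By \eqref{small}, both $\bA-I$ and $\bB-I$ have norm at most $C\omega$ in $L^{4n}(B_3)$.

Fix $\zeta\in C_c^\infty(B_3)$ with $0\le\zeta\le1$ and $\zeta=1$ in $B_2$. Testing \eqref{heq} with $\zeta^2h$ gives
\[Q:=\int\langle\bB\nabla(\zeta h),\nabla(\zeta h)\rangle=\int h^2\langle\bB\nabla\zeta,\nabla\zeta\rangle-\eps\int g\,\zeta^2h .\]
Since $\frac2r+\frac1n=1$, the first term on the right is at most $C\Ex^2$. By \eqref{trace} and \eqref{Blower}, the second is at most $C\eps\,\Df^{1/2}Q^{1/2}$. Therefore $Q\le CN^2$, and the first inequality in \eqref{energy} follows from \eqref{Blower}.

Define $q$ by $\frac1q=\frac12+\frac1{4n}$, and let $q^*$ be its Sobolev conjugate. Then $\frac1{q^*}=\frac1r-\frac1{4n}$. We have $|\xi|^2\le C|D^2U|\langle\bB\xi,\xi\rangle$ for all $\xi\in\R^n$. The inequalities of Sobolev and H\"older yield
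\begin{equation}\label{Sob}
\|\zeta h\|_{q^*}\le C\,\|\nabla(\zeta h)\|_q\le C\,\|D^2U\|_{L^{2n}(B_3)}^{1/2}\,Q^{1/2}\le CN .
\end{equation}
This proves the second inequality in \eqref{energy}.

Let $G$ be the fundamental solution of the Laplacian, and put $v=v_1+v_2$, where
\[v_1=\eps\,G*(g\,\mathbf 1_{B_2})\,,\qquad v_2=\sum_{i,j}\partial_{ij}G*\big((I-\bB)_{ij}\,h\,\mathbf 1_{B_2}\big).\]
By \eqref{heq}, $H=h-v$ is harmonic in $B_2$. The Calder\'on--Zygmund inequality and \eqref{Sob} give $\|v_2\|_r\le C\omega N$. We estimate $v_1$ by duality. The conjugate exponent $r'$ satisfies $\frac1{r'}-\frac1n=\frac1r$. So for $\xi\in C_c^\infty(B_2)$ the function $\phi=\zeta\,(G*\xi)$ has $\|\nabla\phi\|_r\le C\|\xi\|_{r'}$. By \eqref{trace},
\[\Big|\int v_1\xi\Big|\le\eps\int|g\,\phi|\le C\eps\,\Df^{1/2}\,\|\bA\|_{L^n(B_3)}^{1/2}\,\|\nabla\phi\|_r\le C\eps\,\Df^{1/2}\|\xi\|_{r'} .\]
This proves the bound on $v$. The bound on $H$ follows from it.
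\end{proof}

\section{One step of renormalization}

For $0<\theta<\frac1{40}$ let $T=\delta_{\theta^2}=\diag(\theta^{2a},\theta^{2b},\dots,\theta^{2b})$. Then
\begin{equation}\label{Tscale}
\det T=\theta^n,\quad U\circ T=\theta^2U,\quad f_0\circ T=f_0,\quad m\circ T=\theta^{-n}m,\quad\rho\circ T=\theta^{2a}\rho .
\end{equation}
Once $\theta$ is chosen, we take $\eps_0$ so small that the diagonal entries of $T$ lie between $\theta/2$ and $2\theta$.

\begin{proposition}\label{PrStep}
There are $\theta$, $\eta$ and $\eps_0$, depending only on $n$, with the following property. If $u\in\mathcal F_\eps$ and $\Ex(u)\le\eta$, then there is a traceless lower triangular matrix $M$ with
\begin{equation}\label{Mbound}
|M|\le\min\{CN(u),\tfrac1{10}\}
\end{equation}
such that the function
\begin{equation}\label{utilde}
\tilde u(x)=\theta^{-2}u(Te^Mx)
\end{equation}
belongs to $\mathcal F_\eps$ and satisfies
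\begin{equation}\label{decay}
\Ex(\tilde u)\le\tfrac12\,\Ex(u)+C\eps\,\Df(u)^{1/2}\le\eta .
\end{equation}
\end{proposition}

\begin{proof}
We shall choose $\theta$, then $\omega$, then $\eta=\eta(\omega)$, and last $\eps_0\le\eta$. Until these choices are made, the constants $C$ do not depend on them. Note that $N\le C\omega$.

Let $h=H+v$ be as in Lemma \ref{LemHarm}. The matrix $S=D^2H(0)$ is traceless, $|S|\le CN$, and
\[H(y)=\textnormal{affine}+\tfrac12\langle Sy,y\rangle+O(N|y|^3)\,,\qquad y\in B_1 .\]
Let $M'$ be the lower triangular matrix whose sum with its transpose is $-S$. It is traceless, and $\langle M'y,y\rangle=-\frac12\langle Sy,y\rangle$. Put $M=T^{-1}M'T$. Then $|M|\le4|M'|\le CN$, so \eqref{Mbound} holds when $\omega$ is small. Since $\det e^M=1$, the function $\tilde u$ is a renormalization of $u$ in the sense of \eqref{renorm}. It is defined in $B_8$.

Let $x\in B_4$ and $y=Tx\in B_{8\theta}$. Then
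\[\theta^2(\tilde u-U)(x)=U(e^{M'}y)-U(y)+h(e^{M'}y)+\textnormal{affine}.\]
By the gradient bound in \eqref{small},
\[U(e^{M'}y)-U(y)=\int_0^1\big\langle\nabla U(e^{tM'}y),M'e^{tM'}y\big\rangle\,\dd t=-\tfrac12\langle Sy,y\rangle+O(\omega N).\]
On the other hand,
\[h(e^{M'}y)=\textnormal{affine}+\tfrac12\langle Sy,y\rangle+O(\omega N+\theta^3N)+v(e^{M'}y).\]
The quadratic terms cancel. Using \eqref{Hv}, we arrive at
\[\Ex(\tilde u)\le C\theta N+C\theta^{-2-n/r}\big(\omega N+\eps\,\Df^{1/2}\big).\]
Choose $\theta$ so that $C\theta\le\frac14$, and then $\omega$ so that $C\theta^{-2-n/r}\omega\le\frac14$. This gives the first inequality in \eqref{decay}. The second holds for small $\eps_0$, because $\Df\le C$.
\end{proof}

The numbers $\theta$ and $\eta$ are now fixed, and constants may depend on them.

\section{A telescoping identity}

Throughout this section $u$, $M$ and $\tilde u$ are as in Proposition \ref{PrStep}, and $h$ is as in Lemma \ref{LemHarm}. The symbols $g$, $N$ and $\Df$ refer to $u$.

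Fix a smooth radial function $\chi$ with $0\le\chi\le1$, equal to $1$ in $B_{1/2}$ and supported in $B_1$. The difference $\chi-\chi\circ T^{-1}$ is nonnegative and is supported in the annulus $\theta/4\le|x|\le1$. Put
\[\psi=m\,(\chi-\chi\circ T^{-1})\,,\qquad d(u)=\int\psi\,g_u .\]
By \eqref{gsign} and \eqref{mbounds},
\begin{equation}\label{dlower}
0\le\int(\chi-\chi\circ T^{-1})\,\rho\,g\le C\,d(u).
\end{equation}
Off the origin we have $L(m\chi)=2\langle\bA\nabla m,\nabla\chi\rangle+m\,L\chi$. This is a bounded symmetric function that vanishes outside $B_1\setminus B_{1/2}$. It defines the linear functional
\[\Phi(\varphi)=\int_{B_1\setminus B_{1/2}}\varphi\;L(m\chi).\]

\begin{lemma}\label{LemFlux}
For $\varphi\in W^{2,2}(B_1)$ we have
\begin{equation}\label{flux}
\int\psi\,L\varphi=\Phi(\varphi)-\Phi(\theta^{-2}\varphi\circ T).
\end{equation}
The functional $\Phi$ vanishes on affine functions. There is a number $\gamma$, with $c\le\gamma\le C$, such that
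\begin{equation}\label{gamma}
\Phi\big(\langle\nabla U,Ex\rangle\big)=\gamma\,E_{11}\qquad\textnormal{for every traceless matrix }E .
\end{equation}
\end{lemma}

\begin{proof}
The matrix $\bA$ is divergence free, and it is bounded near the support of $\psi$. Hence $\int\psi L\varphi=\int\varphi L\psi$. By \eqref{Tscale},
\[L\big(m\cdot(\chi\circ T^{-1})\big)=\theta^{-n-2}\,\big(L(m\chi)\big)\circ T^{-1}\]
off the origin. A change of variables now gives \eqref{flux}. Taking $\varphi=1$, we find $\Phi(1)=0$. Also $\Phi(x_i)=0$ by symmetry.

The left hand side of \eqref{gamma} does not change when $E$ is conjugated by an element of $O(1)\times O(n-1)$. The average of these conjugates is $\frac{E_{11}}{n-1}\diag(n-1,-1,\dots,-1)$. Thus \eqref{gamma} holds with $\gamma=\Phi(z)/(n-1)$. As $\eps\to0$, Lemma \ref{LemAdj}, \eqref{Uclose} and Green's formula yield
\[\Phi(z)\to\int_{B_1\setminus B_{1/2}}P\,\Delta\big(\chi P\,|x|^{-n-2}\big)=(n+2)\int_{\Sph}P^2>0 .\qedhere\]
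\end{proof}

\begin{proposition}\label{PrTel}$\textnormal{\textsc{(Telescoping Identity)}}$
We have
\begin{equation}\label{tel}
\gamma\,M_{11}=\eps\,d(u)+\Phi(\tilde u-U)-\Phi(u-U)+O(N^2).
\end{equation}
\end{proposition}

\begin{proof}
For $0\le t\le1$ let $V_t=D^2U+tD^2h$ and $F(t)=\int\psi\det V_t$. Then
\[F(1)-F(0)=\eps\,d(u)\,,\qquad F'(0)=\int\psi\,Lh .\]
By \eqref{parts},
\[F''(t)=-n(n-1)\int[D^2\psi,\nabla h\otimes\nabla h,V_t,\dots,V_t].\]
Put $W=D^2u+D^2U$. We have $0\le V_t\le W$. On the support of $\psi$ we also have $W\ge D^2U\ge cI$, and so $-CW\le D^2\psi\le CW$ by \eqref{mbounds}. Monotonicity of the mixed discriminant, \eqref{cofform} and \eqref{energy} give
\[|F''(t)|\le C\int_{B_1}\langle(\cof W)\nabla h,\nabla h\rangle\le CN^2 .\]
Write $\hat h=\theta^{-2}h\circ T$. By Taylor's formula and \eqref{flux},
\begin{equation}\label{tel1}
\eps\,d(u)=\Phi(u-U)-\Phi(\hat h)+O(N^2).
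\end{equation}

Up to an affine function,
\[\tilde u-U=\hat h+(\hat h\circ e^M-\hat h)+(U\circ e^M-U).\]
By \eqref{energy} and \eqref{Mbound},
\[\|\hat h\circ e^M-\hat h\|_{L^1(B_1)}\le C|M|\,\|\nabla\hat h\|_{L^1(B_2)}\le CN^2 .\]
By \eqref{Uclose}, $U\circ e^M-U=\langle\nabla U,Mx\rangle+O(N^2)$ in $B_1\setminus B_{1/2}$. Therefore \eqref{gamma} gives
\[\Phi(\tilde u-U)=\Phi(\hat h)+\gamma\,M_{11}+O(N^2).\]
Combined with \eqref{tel1}, this is \eqref{tel}.
\end{proof}

The quantity $d(u)$ involves only an annulus, while the deficit involves a ball. The next lemma will allow us to compare their sums. Put
\[J(u)=\int\chi\,\rho\,g_u\,,\qquad0\le J(u)\le C .\]

\begin{lemma}\label{LemCompare}
With $R=d(u)+N^2+N\Df^{1/2}$, we have
\begin{equation}\label{compare}
J(u)\le\tfrac12J(\tilde u)+CR\,,\qquad\Df(\tilde u)\le J(\tilde u)+CR .
\end{equation}
\end{lemma}

\begin{proof}
Let $\hat g=g\circ T$ and $\chi_1(x)=\chi(x/8)$. In $B_8$ we have
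\[g_{\tilde u}=\hat g\circ e^M+\eps^{-1}(f_0\circ e^M-f_0).\]
The last term is bounded by $3$. It vanishes unless $\rho(e^Mx)$ and $\rho(x)$ differ in sign, which forces $|\rho(x)|\le C|M|$. Such points form a subset of $B_8$ of measure at most $C|M|$.

Let $\varphi$ be either $\chi$ or $\chi_1$. The function $\varphi\rho$ is Lipschitz, and $\|\hat g\|_{L^1(B_9)}\le C\Df^{1/2}$ by \eqref{trace}. After the change of variables $y=e^Mx$ we therefore obtain
\begin{equation}\label{shift}
\Big|\int\varphi\rho\,g_{\tilde u}-\int\varphi\rho\,\hat g\Big|\le C|M|\,\Df^{1/2}+C|M|^2\le CR .
\end{equation}
By \eqref{Tscale},
\begin{equation}\label{rescale}
\int(\varphi\circ T^{-1})\,\rho\,g=\theta^{n+2a}\int\varphi\rho\,\hat g .
\end{equation}
Now \eqref{dlower}, \eqref{rescale} and \eqref{shift} give
\[J(u)\le C\,d(u)+\theta^{n+2a}\int\chi\rho\,\hat g\le\tfrac12J(\tilde u)+CR .\]
Since $TB_8\subset B_{1/2}$, we have $\chi_1\circ T^{-1}\le\chi$. The same three relations then give
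\[\Df(\tilde u)-J(\tilde u)\le\int(\chi_1-\chi)\,\rho\,g_{\tilde u}\le C\int(\chi-\chi\circ T^{-1})\,\rho\,g+CR\le CR .\qedhere\]
\end{proof}

\section{Summation over scales}

Let $u_0\in\mathcal F_\eps$ satisfy $\Ex(u_0)\le\eta$. By \eqref{decay}, Proposition \ref{PrStep} can be applied indefinitely. It produces matrices $M_k$ and functions $u_{k+1}=\tilde u_k$, so that
\begin{equation}\label{Ak}
u_j(x)=\theta^{-2j}u_0(A_jx)\,,\qquad A_j=Te^{M_0}\,Te^{M_1}\cdots Te^{M_{j-1}} .
\end{equation}
Each factor $Te^{M_k}$ has norm less than $1$. All factors are lower triangular, and hence
\begin{equation}\label{A11}
(A_j)_{11}=\theta^{2aj}\exp\sum_{k<j}(M_k)_{11} .
\end{equation}

\begin{proposition}\label{PrSum}
If $\eps_0$ is small enough, then for every $j\ge1$
\begin{equation}\label{sumN}
\sum_{k<j}N(u_k)^2\le C+C\eps^2\sum_{k<j}\Df(u_k)
\end{equation}
and
\begin{equation}\label{sumM}
\sum_{k<j}(M_k)_{11}\ge c\,\eps\sum_{k<j}\Df(u_k)-C .
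\end{equation}
\end{proposition}

\begin{proof}
Denote by $\mathbf N$, $\mathbf D$ and $\mathbf d$ the sums of $N(u_k)^2$, $\Df(u_k)$ and $d(u_k)$ over $0\le k<j$. Squaring \eqref{decay}, we get
\[\Ex(u_{k+1})^2\le\tfrac12\,\Ex(u_k)^2+C\eps^2\,\Df(u_k).\]
Summation gives $\mathbf N\le C+C\eps^2\mathbf D$, which is \eqref{sumN}.

Next we sum the two inequalities in \eqref{compare}. The first bounds the sum of $J(u_k)$, and then the second bounds $\mathbf D$. As $J$ and $\Df$ are bounded, the end terms contribute only a constant. We find
\[\mathbf D\le C\big(1+\mathbf d+\mathbf N+\sqrt{\mathbf N\mathbf D}\,\big),\]
and therefore $\mathbf D\le C(1+\mathbf d+\mathbf N)$. In view of \eqref{sumN}, for small $\eps_0$ this becomes
\begin{equation}\label{Dd}
\mathbf D\le C(1+\mathbf d).
\end{equation}

Finally we sum \eqref{tel}. Of the terms containing $\Phi$ only two remain. They are bounded, because $|\Phi(u_k-U)|\le C\,\Ex(u_k)\le C$. By \eqref{Dd} and \eqref{sumN},
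\[\gamma\sum_{k<j}(M_k)_{11}\ge\eps\,\mathbf d-C\,\mathbf N-C\ge(c\,\eps-C\eps^2)\,\mathbf D-C .\]
For small $\eps_0$ this is \eqref{sumM}.
\end{proof}

We call a function $u\in\mathcal F_\eps$ \emph{round} if it is of class $C^1$, $u(0)=0$, $\nabla u(0)=0$, and
\[\min_{\ell\ \textnormal{affine}}\big\|u-\tfrac12|x|^2-\ell\big\|_{L^r(B_4)}\le\frac\eta2 .\]
This property is invariant under rotations. For small $\eps_0$ it implies $\Ex(u)\le\eta$.

\begin{proposition}\label{PrRound}
If $u$ is round, then $u(x)\le C|x|^{1+\alpha}$ for $|x|\le c$.
\end{proposition}

\begin{proof}
Run the above construction with $u_0=u$. Since $\Ex(u_j)\le\eta$, there are affine functions $\ell_j$ such that the convex functions $u_j-\ell_j$ are bounded in $L^r(B_4)$. They are then bounded in $B_2$, together with their gradients. As $u_j$ and $\nabla u_j$ vanish at the origin, the $\ell_j$ are bounded too. So $u_j\le C_0$ in $\overline{B_1}$, where $C_0=C_0(n)$.

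Consider the compact convex sets
\begin{equation}\label{Sj}
S_j=\{x\in\overline{B_1}\colon u(x)\le C_0\,\theta^{2j}\}.
\end{equation}
Let $e_1=(1,0)$. By \eqref{Ak}, $A_je_1\in S_j$. Hence \eqref{A11} and \eqref{sumM} yield
\begin{equation}\label{width}
\max_{x\in S_j}x_1\ \ge\ c\,\theta^{2aj}\exp\Big(c\,\eps\sum_{k<j}\Df(u_k)\Big)\ \ge\ c\,\theta^{2aj}.
\end{equation}
The same argument applies to every rotation of $u$, with the same constants. So the support function of $S_j$ is at least $c\,\theta^{2aj}$ in every direction, and $S_j$ contains the ball of this radius about the origin. In other words,
\[|x|\le c\,\theta^{2aj}\quad\Longrightarrow\quad u(x)\le C_0\,\theta^{2j}\,,\qquad j=1,2,\dots\]
The proposition follows, since $1/a=1+\alpha$.
\end{proof}

\section{H\"older continuity, proof of Theorem \ref{ThMain}}\label{SecMain}

\begin{proof}
For $x_0\in\Omega$ let $\ell_{x_0}$ be the affine function tangent to $u$ at $x_0$. By strict convexity there is $t>0$ such that the sections $\{u<\ell_{x_0}+t\}$, $x_0\in F$, lie in one compact subset of $\Omega$. Each of them contains a ball of fixed radius about $x_0$. By John's lemma, a renormalization turns $u-\ell_{x_0}-t$ into a normalized solution $\bar u$ in a domain $S$. The matrices involved, and their inverses, are bounded uniformly in $x_0\in F$.

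The point $x_0$ corresponds to the minimum point $\bar x$ of $\bar u$, and $\dist(\bar x,\partial S)\ge c$ by (A). Let $v$ be the function in (B). The comparison principle gives
\[e^{\eps/n}v\le\bar u\le e^{-\eps/n}v ,\]
so $|\bar u-v|\le C\eps$. The matrix $A=(D^2v(\bar x))^{-1/2}$ has determinant $1$, and $|A|+|A^{-1}|\le C$. Put $\tau=\eps^{1/3}$. In $B_4$ the function
\[\tau^{-2}\big(\bar u(\bar x+\tau Ax)-\bar u(\bar x)\big)\]
differs from $\frac12|x|^2$ by an affine function and an error of size at most $C(\tau+\eps\tau^{-2})\le C\eps^{1/3}$. It is therefore round, once $\eps_0(n)$ is small enough.

We apply Proposition \ref{PrRound} and return to the original variables. This gives constants $C_1$ and $r_1>0$, which depend on $u$, $F$ and $K$, such that
\[0\le u(x)-\ell_{x_0}(x)\le C_1|x-x_0|^{1+\alpha}\qquad\textnormal{for }x_0\in F,\ |x-x_0|\le2r_1 .\]
Let $s=|y-x_0|\le r_1$. In the ball of radius $s$ about $y$, the convex function $u-\ell_{x_0}$ takes values between $0$ and $C_1(2s)^{1+\alpha}$. Hence
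\[|\nabla u(y)-\nabla u(x_0)|\le4C_1s^\alpha .\]
This proves the upper bound in \eqref{biHolder}.

The same bound applies to the Legendre transform $u^*$ in balls contained in $\nabla u(\Omega)$, see Section \ref{SecAlex}. So $(\nabla u)^{-1}$ is locally $\alpha$-H\"older continuous. On the compact set $\nabla u(F)$ this is the lower bound in \eqref{biHolder}.

It remains to check sharpness. We have $U(x_1,0)=U(1,0)\,|x_1|^{1+\alpha}$, so the upper exponent cannot be increased. The Legendre transform $U^*$ also satisfies \eqref{MA}, because $\lambda\Lambda=1$. On the axis, $|\nabla U^*|$ is a constant multiple of $|x_1|^{1/\alpha}$. So the lower exponent cannot be decreased.
\end{proof}

\section{Rigidity, proof of Theorem \ref{ThRigid}}

\begin{proof}
The hypothesis and the conclusion are both invariant under renormalizations that fix the origin. As in Section \ref{SecMain}, we may thus assume that $u$ is round. Let $\Ex_k$ be the infimum of $\Ex(\theta^{-2k}u\circ A)$ over all matrices with $|A|\le1$ and $|\det A|=\theta^{nk}$.

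There are $\nu>0$ and points $y\ne0$, arbitrarily close to the origin, such that $u(y)\ge\nu|y|^{1+\alpha}$. Given such a point, let $j$ be the least integer with $C_0\theta^{2j}<\nu|y|^{1+\alpha}$. Then $|y|\le C_\nu\theta^{2aj}$, and $y$ lies outside the convex set $S_j$ in \eqref{Sj}. We separate $y$ from $S_j$ by a hyperplane. After a rotation,
\[\max_{x\in S_j}x_1\le C_\nu\,\theta^{2aj}.\]
For the sequence $u_k$ generated by the rotated function, \eqref{width} gives $\eps\sum_{k<j}\Df(u_k)\le C_\nu$. Then \eqref{sumN} yields
\[\sum_{k<j}\Ex_k^2\le\sum_{k<j}\Ex(u_k)^2\le C_\nu .\]
The numbers $\Ex_k$ do not depend on the rotation, and $j$ can be arbitrarily large. Hence $\Ex_k\to0$.

So there are matrices $A_k$ with $|\det A_k|=\theta^{nk}$, and affine functions $\ell_k$, such that
\[\theta^{-2k}u\circ A_k-\ell_k\to U\qquad\textnormal{in }L^r(B_4).\]
By convexity, these functions and their gradients converge locally uniformly. Evaluating both at the origin, we see that $\ell_k\to0$. The theorem follows with $t_k=\theta^{2k}$.
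\end{proof}

\section{Equation for the exponent, proof of Theorem \ref{ThODE}}

\begin{proof}
In this section we regard $U$ as a function of $x=x_1>0$ and $y=|x'|>0$. Put
\[p=U_x\,,\quad q=U_y\,,\quad X=xp\,,\quad Y=yq\,,\quad w=\frac{p\,q^{n-1}}{f_0\,x\,y^{n-1}}\,.\]
All these quantities are positive. Off $\Sigma$, the equation $\det D^2U=f_0$ reads
\[q^{n-2}\,\dd p\wedge\dd q=f_0\,y^{n-2}\,\dd x\wedge\dd y .\]
The functions $x,y,p,q$ have degrees $a,b,1-a,1-b$. Contracting with the field $Z$, we obtain
\begin{equation}\label{contract}
w\,\big((1-a)\,\dd\log q-(1-b)\,\dd\log p\big)=a\,\dd\log y-b\,\dd\log x .
\end{equation}

We restrict this identity to the level curve $U=1$. There $aX+bY=1$, so we may write $s=aX$ and $1-s=bY$. Also $X\,\dd\log x+Y\,\dd\log y=0$, so the curve has a parameter $\tau$ with
\[\dd\log x=Y\,\dd\tau\,,\qquad\dd\log y=-X\,\dd\tau .\]
Consequently,
\[\dd\log p=\frac{\dd s}s-Y\,\dd\tau\,,\qquad\dd\log q=-\frac{\dd s}{1-s}+X\,\dd\tau ,\]
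and \eqref{contract} becomes
\begin{equation}\label{dtau}
\big(1+(X+Y-1)\,w\big)\,\dd\tau=w\,\Big(\frac{1-b}s+\frac{1-a}{1-s}\Big)\,\dd s .
\end{equation}
Since $X+Y>1$, the function $s$ is strictly increasing along the curve. It runs from $0$ at $x=0$ to $1$ at $y=0$. In terms of $s$,
\[z=(n-1)X-Y=\frac{ns-2a}{2ab}\,,\]
so the curve meets $\Sigma$ at $s=s_0$. On either side of this point $f_0$ is constant, and
\[\dd\log w=\frac{\dd s}s-(n-1)\frac{\dd s}{1-s}+2z\,\dd\tau .\]
Substituting $\dd\tau$ from \eqref{dtau}, we obtain \eqref{ODE}.

Near both ends of the curve $U$ is smooth and has a positive Hessian. Hence $w$ has finite positive limits at $s=0$ and $s=1$. The right hand side of \eqref{ODE} must vanish in these limits, since otherwise $\log w$ would be unbounded. This gives
\[w(0+)=\frac b{1-b}\,,\qquad w(1-)=\frac a{1-a}\,.\]
Let $w_-$ and $w_+$ be the two branches of $w$. The product $f_0w$ is continuous, because $U\in C^1$. Thus $\Lambda\,w_-(s_0)=\lambda\,w_+(s_0)$, which is \eqref{Kformula}.

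As for uniqueness, the right hand side of \eqref{ODE} is decreasing in $w>0$ when $s<s_0$, and increasing when $s>s_0$. For two positive solutions $w_1$ and $w_2$, the function $|\log w_1-\log w_2|$ is therefore nonincreasing on $(0,s_0]$ and nondecreasing on $[s_0,1)$. If it tends to zero at $s=0$, respectively at $s=1$, then it vanishes on the whole interval.
\end{proof}

\section{Remarks}

\begin{remark}\label{RemInv}
The proof of Theorem \ref{ThMain} works for every choice of the angle $\beta$ allowed in Section \ref{SecU}. All these choices therefore lead to the same exponent $\alpha_n(K)$. If $K_j\to K\in(1,K_0]$, the compactness argument of that section shows that every limit point of the triples $(a_j,\varphi_j,\beta_j)$ is an allowed choice for $K$. Hence $\alpha_n$ is continuous on $(1,K_0]$. It is injective by \eqref{Kformula}, and it tends to $1$ as $K\to1$. So $\alpha_n$ is a decreasing homeomorphism of $(1,K_0]$ onto $[\alpha_n(K_0),1)$, and \eqref{Kformula} is a formula for its inverse.
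\end{remark}

\begin{remark}
The inequality $\Gamma(\frac n2)\le\big(\frac{n-1}2\big)^{1/2}\,\Gamma(\frac{n-1}2)$ gives
\[\kappa_n\le\frac4{\sqrt{2\pi}}\Big(1-\frac1n\Big)^{n/2}<\frac4{\sqrt{2\pi e}}<1 .\]
By \eqref{expansion}, in every dimension $n\ge3$ we have $\alpha_n(K)>K^{-1/2}$ for all $K>1$ sufficiently close to $1$.
\end{remark}

\section{An example}

\begin{example}
Let $\varrho_0$ and $\varrho_1$ be probability densities on bounded domains $\Omega_0,\Omega_1\subset\R^n$, where $\Omega_1$ is convex. Suppose that
\[\frac{\sup\varrho_0}{\inf\varrho_0}\cdot\frac{\sup\varrho_1}{\inf\varrho_1}\le K\,,\qquad1<K\le K_0(n).\]
By \cite{C4}, the optimal transport map for the quadratic cost is the gradient of a convex function that is locally a strictly convex Alexandrov solution in $\Omega_0$, with contrast $K$. By Theorem \ref{ThMain}, this map is locally H\"older continuous with exponent $\alpha_n(K)$.

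No larger exponent holds for all such data. Indeed, take $\Omega_1=B_1$ with the uniform density, and $\Omega_0=(\nabla U)^{-1}(B_1)$ with $\varrho_0=f_0/|B_1|$. The map $\nabla U$ carries $\varrho_0$ to $\varrho_1$. Being the gradient of a convex function, it is the optimal map. Its H\"older exponent at the origin is exactly $\alpha_n(K)$.
\end{example}

\end{document}
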